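\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand\theintrotheorem{\Alph{introtheorem}}
\numberwithin{equation}{section}

\newcommand\kk{\Bbbk}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cG{\mathcal G}
\newcommand\cN{\mathcal N}
\newcommand\mm{\mathfrak m}
\newcommand\one{\mathbf 1}
\newcommand\Ver{\mathrm{Ver}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\tr{\operatorname{tr}}
\newcommand\len{\operatorname{len}}
\renewcommand\o{\otimes}

\title{Constant Jordan types and the Verlinde category}
\author{Claude}
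\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A module of constant Jordan type over an elementary abelian $p$-group of rank at least two determines an object of $\Ver_p$. We classify the objects that arise, up to multiples: they are those $X$ whose non-invertible simple summands all occur in $L_1\o X$. The necessity of this condition is a conjecture of Suslin. We also prove a conjecture of Rickard on gaps in constant Jordan types and a rank bound conjectured by Carlson, Friedlander and Pevtsova. In rank two, we determine all stable types with fewer than $p$ blocks.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CFNO}, maximal nilpotence of the higher Verlinde categories is deduced from formulas for the top degrees of the symmetric and exterior algebras of simple objects. For a non-invertible simple object of $\Ver_p$, these two degrees add up to $p$. This first case has an older application, due to Benson \cite{Ben10}, to a realization problem in modular representation theory. Here we solve that problem up to multiples.

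Let $\kk$ be algebraically closed of characteristic $p>0$, and let $E$ be an elementary abelian $p$-group of rank $r\ge2$. Write
$$
R:=\kk E=\kk[x_1,\dots,x_r]/(x_1^p,\dots,x_r^p),\qquad V:=\kk x_1\oplus\dots\oplus\kk x_r .
$$
Following Carlson, Friedlander and Pevtsova \cite{CFP}, an $R$-module $M$ has \emph{constant Jordan type} if all non-zero $\theta\in V$ act on it with the same Jordan normal form. If this form has $a_i$ blocks of size $i$, then restriction to any $\theta$ followed by semisimplification gives the object
$$
X(M):=\bigoplus_{i=1}^{p-1}L_{i-1}^{\oplus a_i}\ \in\Ver_p .
$$
We call such objects \emph{realizable}. The problem of finding them was posed in \cite[Section~9]{CFP}. Benson's theorem says that a non-invertible simple object is not realizable.

\begin{introtheorem}[Theorem~\ref{thm:classification}]\label{thm:A}
Let $X\in\Ver_p$. Then $X^{\oplus n}$ is realizable for some $n\ge1$ if and only if every non-invertible simple summand of $X$ is also a summand of $L_1\o X$.
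\end{introtheorem}

In particular, the answer does not depend on $r$. The ``only if'' direction comes from part (a) of the next theorem, known as Suslin's conjecture. Part (b) is Rickard's conjecture. See \cite[Section~9]{CFP} for the former and \cite{Ben17} for both.

\begin{introtheorem}[Theorems~\ref{thm:rickard} and~\ref{thm:bounds}]\label{thm:B}
Let $M$ have constant Jordan type, with $a_i$ blocks of size $i$ for $1\le i\le p$.

(a) If $2\le i\le p-1$ and $a_i\ne0$, then $a_{i-1}\ne0$ or $a_{i+1}\neq0$.

(b) If $1\le i\le p-1$ and $a_i=0$, then $p$ divides $a_{i+1}+\dots+a_p$.
\end{introtheorem}

Part (b) shows that passing to multiples in Theorem~\ref{thm:A} cannot be avoided. So does the following quantitative form of part (a).

\begin{introtheorem}[Theorem~\ref{thm:bounds}]\label{thm:C}
In the same situation, if $2\le i\le p-2$ and $a_i\ne0$, then
$$
(a_{i-1}+a_{i+1}+1)^2\ge r\qquad\text{and}\qquad a_i\,(a_{i-1}+a_{i+1})\ge r-1 .
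$$
\end{introtheorem}

The second inequality is sharp. For $p\ge5$, it shows that $L_1\oplus\one^{\oplus j}$ can only be realizable if $j\ge r-1$, which is another conjecture from \cite[Section~9]{CFP}.

To our knowledge, these three conjectures were open; the most recent systematic account we know is \cite{Ben17}. The closest earlier results treat one non-projective block \cite{Ben10}, two such blocks \cite{Bal}, and non-projective parts of dimension at most $\min(r-1,p-2)$ \cite{Ben13}. They use symmetric and exterior powers or Chern classes.

Our main technique is to keep track of the action of $R$ on the vector bundles attached to $M$ in \cite{FP,BP}. We work with bundles on which $\theta$ has square zero but does not vanish. Rickard's conjecture then follows by taking a trace over the dual numbers, and Suslin's by studying a degeneracy locus in $\PP(V)\times\PP(V)$. This is done in Section~\ref{sec:obstructions}. For the converse, in Section~\ref{sec:realization} we filter the polynomial ring so that powers of $\theta^p$ count slightly more than their degree. This produces families of modules with only two adjacent block sizes, which we turn into single modules by extending a construction of Benson and Pevtsova \cite{BP}.

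Some consequences, including an exact classification for fewer than $p$ blocks in rank two, are collected in Section~\ref{sec:consequences}.

\subsection*{Scope} We do not determine the least $n$ in Theorem~\ref{thm:A}, so the exact list of realizable objects remains unknown in general. We also make no claim about the classification of tensor categories, which is the motivation of \cite{CFNO}. The degree formulas from that paper are used only in Section~\ref{sec:degrees}.

\section{Background}

We keep the notation $\kk,p,r,R,V$ from the introduction. All $R$-modules are finite-dimensional. We write $S:=\kk[x_1,\dots,x_r]$ and $\mm:=(x_1,\dots,x_r)\subset S$.

\subsection{Jordan types}
For non-zero $\theta\in V$, the subalgebra $\kk[\theta]\subset R$ is isomorphic to $\kk[t]/(t^p)$, and $R$ is free over it. We write $[i]$ for its indecomposable module of dimension $i$. The \emph{stable Jordan type} of $\theta$ on a module is its Jordan type with the blocks $[p]$ removed. Equivalently, it is the isomorphism class of the restriction in the stable category of $\kk[\theta]$.

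Direct sums of modules of constant Jordan type have constant Jordan type. So does the syzygy $\Omega M$ of such a module $M$, and its stable type arises from that of $M$ by replacing each $[i]$ with $[p-i]$. In particular, $\kk$ and $\Omega\kk$ have stable types $[1]$ and $[p-1]$.

\subsection{The Verlinde category}
The category $\Ver_p$ is the semisimplification of the category of representations of the cyclic group of order $p$, see \cite{Ost}. We label its simple objects $L_0=\one,L_1,\dots,L_{p-2}$ as in \cite{CFNO}. The block $[i]$ is sent to $L_{i-1}$ for $i<p$, and to zero for $i=p$. The object $L_{i-1}$ is non-invertible exactly when $2\le i\le p-2$. For such $i$ and $X=\bigoplus_sL_{s-1}^{\oplus a_s}$, the fusion rules give
\begin{equation}\label{eq:fusion}
[L_1\o X:L_{i-1}]=a_{i-1}+a_{i+1}.
\end{equation}
A \emph{run} of $X$ is a maximal interval in $\{1,\dots,p-1\}$ on which $a_s\ne0$. We call it \emph{interior} if it contains neither $1$ nor $p-1$.

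\subsection{Vector bundles}\label{sec:bundles}
Suppose a morphism of vector bundles on a reduced variety has the same rank at all closed points. Then its kernel and image are subbundles, and their formation commutes with taking fibres.

Let $\PP(V)$ be the variety of lines in $V$. An $R$-module $M$ defines a morphism $M\o\cO(-1)\to M\o\cO$ which is the action of $\theta$ over the point $[\theta]$. If $M$ has constant Jordan type, the subspaces
$$
K_j:=\ker(\theta^j\colon M\to M),\qquad \theta^lK_j,
$$
and their sums have dimensions independent of $\theta$. They therefore form subbundles of $M\o\cO$. Since $R$ is commutative, it acts on these bundles and their quotients by $\cO$-linear endomorphisms.

We will use the following standard fact.

\begin{lemma}\label{lem:diagonal}
If a closed subset $B\subset\PP(V)\times\PP(V)$ surjects onto the first factor, then it meets the diagonal.
\end{lemma}

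\begin{proof}
Some irreducible component of $B$ has dimension at least $r-1$. The closure of its preimage in $V\times V$ is an irreducible cone of dimension at least $r+1$. This cone meets the diagonal subspace, which has codimension $r$, in a point $(\theta,\theta)\neq0$.
\end{proof}

\section{Obstructions}\label{sec:obstructions}

In this section, $M$ has constant Jordan type with $a_i$ blocks of size $i$.

\subsection{Traces} We begin with Rickard's conjecture.

\begin{theorem}\label{thm:rickard}
If $1\le i\le p-1$ and $a_i=0$, then $p$ divides $n:=a_{i+1}+\dots+a_p$.
\end{theorem}

\begin{proof}
Choose linearly independent $x,y\in V$. On the projective line they span, let $\cG$ be the vector bundle with fibres $\theta^{i-1}M/\theta^{i+1}M$. A block $[s]$ contributes $0$ to this fibre if $s<i$, and a block $[2]$ if $s>i$. As $a_i=0$, every fibre is free of rank $n$ over $\kk[\theta]/(\theta^2)$.

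On the chart $\operatorname{Spec}\kk[\lambda]$, put $t:=x+\lambda y$. Then $\cG$ is locally free of rank $n$ over $\cO[t]/(t^2)$. Indeed, lifts of a basis of a fibre generate locally by Nakayama's lemma, and the ranks over $\cO$ agree. Each $z\in V$ acts $\cO[t]/(t^2)$-linearly, so it has a trace
$$
\tr(z)=\sigma(z)+\tau(z)\,t,\qquad \sigma(z),\tau(z)\in\kk[\lambda].
$$
On the chart $\operatorname{Spec}\kk[\lambda^{-1}]$ the same applies with $t':=\lambda^{-1}x+y$, and gives a coefficient $\tau'(z)\in\kk[\lambda^{-1}]$ of $t'$. On the overlap $t'=\lambda^{-1}t$ and the traces agree. Hence
$$
\tau(z)=\lambda^{-1}\tau'(z)\ \in\ \kk[\lambda]\cap\lambda^{-1}\kk[\lambda^{-1}]=0 .
$$
On the other hand, $\tr(x)+\lambda\tr(y)=\tr(t)=nt$. Comparing coefficients of $t$ gives $n=0$ in $\kk$.
\end{proof}

\subsection{Derivatives}\label{sec:derivatives}
Fix a non-zero $\theta\in V$. Constancy of the Jordan type restricts how the other elements of $V$ act on the kernels $K_j$.

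\begin{lemma}\label{lem:derivative}
Let $y\in V$, $j\ge1$ and $m\in K_j$. There is $m_1\in K_{j+1}$ such that
\begin{align}
j\,ym+\theta m_1&\in K_{j-1},\label{eq:first}\\
\tbinom j2\,y^2m+j\,y\theta m_1&\in K_{j-2}+\theta^2K_{j+2}\qquad\text{if }j\ge2.\label{eq:second}
\end{align}
In particular, $VK_j\subset K_{j-1}+\theta K_{j+1}$ for $1\le j\le p-1$.
\end{lemma}

\begin{proof}
The kernels of $(\theta+\lambda y)^j$ form a vector bundle near $\lambda=0$. So $m$ extends to a power series $m+\lambda m_1+\lambda^2m_2+\cdots$ annihilated by $(\theta+\lambda y)^j$. The coefficients of $\lambda$ and, for $j\ge2$, of $\lambda^2$ give
$$
\theta^{j-1}\bigl(j\,ym+\theta m_1\bigr)=0,\qquad
\theta^{j-2}\bigl(\tbinom j2y^2m+j\,y\theta m_1+\theta^2m_2\bigr)=0 .
$$
Multiplying the first equation by $\theta$ shows $m_1\in K_{j+1}$. Multiplying the second by $\theta^2$ then shows $m_2\in K_{j+2}$. The assertions follow.
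\end{proof}

Now fix $2\le i\le p-1$, and set $a:=a_i$ and $b:=a_{i-1}+a_{i+1}$. Our main tool is the $R$-module
$$
H=H_\theta:=K_i\big/\bigl(K_{i-2}+\theta^2K_{i+2}\bigr).
$$
A block $[i]$ of $M$ contributes a block $[2]$ to $H$. A block $[i-1]$ or $[i+1]$ contributes a block $[1]$, and the other blocks contribute nothing. Put
$$
H_1:=\ker(\theta\colon H\to H),\qquad H_2:=\theta H,\qquad F:=H/H_1 .
$$
Thus $\dim F=a$, and we identify $F$ with $H_2$ via $\theta$. Inspecting the same three blocks shows that $H_1$ is the image of $K_{i-1}+\theta K_{i+1}$, and that
$$
H_1/H_2=G^-\oplus G^+,
$$
where $G^-$ is the image of $K_{i-1}$ and $G^+$ is the image of $\theta K_{i+1}$. We have $\dim G^\pm=a_{i\pm1}$.

\begin{lemma}\label{lem:H}
Let $y\in V$.

(a) We have $yH\subset H_1$ and $yH_2=0$.

(b) Assume $i\le p-2$. Then $yH_1\subset H_2$, so $y$ induces linear maps $u_y^\pm\colon F\to G^\pm$ and $w_y^\pm\colon G^\pm\to H_2=F$. They satisfy
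$$
(i-1)\,w_y^-u_y^-=(i+1)\,w_y^+u_y^+ .
$$
\end{lemma}

\begin{proof}
(a) The first claim is the last assertion of Lemma~\ref{lem:derivative} for $j=i$. It implies $yH_2=\theta yH\subset\theta H_1=0$.

(b) The same assertion for $j=i-1$ and $j=i+1$ gives
$$
yK_{i-1}\subset K_{i-2}+\theta K_i,\qquad y\theta K_{i+1}\subset\theta K_i+\theta^2K_{i+2}.
$$
Hence $yH_1\subset H_2$. Let $m\in K_i$ have class $f\in F$, and take $m_1$ from Lemma~\ref{lem:derivative} for $j=i$. By \eqref{eq:first}, the class of $\theta m_1$ in $G^+$ is $-i\,u_y^+f$. So the classes of $y^2m$ and $y\theta m_1$ in $H_2$ are
$$
(w_y^-u_y^-+w_y^+u_y^+)f\qquad\text{and}\qquad -i\,w_y^+u_y^+f .
$$
Now \eqref{eq:second} reads $\binom i2(w_y^-u_y^-+w_y^+u_y^+)=i^2\,w_y^+u_y^+$. Multiplying by $2/i$ gives the stated identity.
\end{proof}

\subsection{Neighbouring blocks}
We now let $\theta$ vary. The use of degeneracy loci below is modelled on the classical bounds for linear spaces of matrices of constant rank, see \cite{Wes}. Here the linear space itself moves with $\theta$.

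\begin{theorem}\label{thm:bounds}
Assume $2\le i\le p-1$ and $a_i\ne0$.

(a) We have $(a_{i-1}+a_{i+1}+1)^2\ge r$. In particular, $a_{i-1}+a_{i+1}\ne0$.

(b) If $i\le p-2$, then $a_i(a_{i-1}+a_{i+1})\ge r-1$.
\end{theorem}

\begin{proof}
By Section~\ref{sec:bundles}, the spaces $H_\theta$ form a vector bundle on $\PP(V)$ with an action of $R$. Therefore
$$
B:=\bigl\{([\theta],[y]) : y\text{ has rank less than }a\text{ on }H_\theta\bigr\}
$$
is closed in $\PP(V)\times\PP(V)$. It misses the diagonal, since $\theta$ has rank $a$ on $H_\theta$. By Lemma~\ref{lem:diagonal}, we can fix $\theta$ such that
\begin{equation}\label{eq:rank}
\text{every non-zero }y\in V\text{ has rank at least }a\text{ on }H=H_\theta .
\end{equation}

(a) By Lemma~\ref{lem:H}(a), the action on $H$ is given by a linear map $V\to\Hom(H/H_2,H_1)$. Both $H/H_2$ and $H_1$ have dimension $a+b$. The square matrices of size $a+b$ and rank at most $a-1$ form an irreducible cone of codimension $(b+1)^2$. Its preimage in $V$ thus has dimension at least $r-(b+1)^2$. By \eqref{eq:rank} this preimage is $\{0\}$, so $r\le(b+1)^2$. As $r\ge2$, we get $b\ne0$.

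(b) Here $p\ge5$, and $i\pm1$ are non-zero in $\kk$. Consider the $2ab$-dimensional space
$$
W:=\Hom(F,G^-\oplus G^+)\oplus\Hom(G^-\oplus G^+,F)
$$
with the non-degenerate quadratic form
$$
(u,w)\mapsto(i-1)\tr(w^-u^-)-(i+1)\tr(w^+u^+).
$$
By Lemma~\ref{lem:H}(b), the form vanishes on the image of the linear map $V\to W$, $y\mapsto(u_y,w_y)$. So this image has dimension at most $ab$.

Suppose $ab\le r-2$. Then the kernel contains some $y\notin\kk\theta$. For this $y$ we have $yH\subset H_2$ and $yH_1=0$, so $y$ acts through an endomorphism of $F=H_2$, while $\theta$ acts through the identity. Since $a\ne0$, this endomorphism has an eigenvalue $c$. Then $y-c\theta$ is non-zero and has rank less than $a$, contradicting \eqref{eq:rank}.
\end{proof}

The module $S/\mm^i$ has constant Jordan type with $a_i=1$, $a_{i-1}=r-1$ and $a_{i+1}=0$. Hence the bound in (b) is attained for all $r$ and all $2\le i\le p-2$.

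\begin{corollary}\label{cor:runs}
If $X$ is realizable, then each interior run of $X$ has at least two elements, and the sum of the multiplicities $a_s$ over the run is divisible by $p$.
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{thm:bounds}(a). For a run $\{e,\dots,d\}$, the second follows by applying Theorem~\ref{thm:rickard} with $i=e-1$ and with $i=d+1$, and subtracting.
\end{proof}

\section{Realization}\label{sec:realization}

For $\alpha\in\kk^r$, write $\theta_\alpha:=\sum_l\alpha_lx_l$ and $\alpha^p:=(\alpha_1^p,\dots,\alpha_r^p)$. Let $\PP':=\operatorname{Proj}\kk[u_1,\dots,u_r]$. We think of a point $[u]\in\PP'$ as the line spanned by
$$
\Theta_u:=\sum_lu_lx_l^p\ \in S,\qquad\text{so that}\quad\Theta_{\alpha^p}=\theta_\alpha^p .
$$

\subsection{From bundles to modules}
The next proposition allows the module to depend on $\theta$, provided that it does so only through $\theta^p$. For bundles with trivial action of $R$, the idea of replacing the coordinates $u_l$ by degree two cohomology operators is the one used in \cite{BP}.

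\begin{proposition}\label{prop:transfer}
Let $\cN$ be a vector bundle on $\PP'$ on which $R$ acts by $\cO$-linear endomorphisms. There is an $R$-module $M$ such that, for all non-zero $\alpha\in\kk^r$, the element $\theta_\alpha$ has the same stable Jordan type on $M$ as on the fibre $\cN(\alpha^p)$.
\end{proposition}

\begin{proof}
\emph{A resolution of $\cN$.} For $e\gg0$, the graded $\kk[u_1,\dots,u_r]$-module $\bigoplus_{n\ge e}H^0(\cN(n))$ has a linear minimal free resolution \cite{EG}. Degree zero endomorphisms lift uniquely to this resolution, because there are no non-zero homotopies of internal degree zero. So $R$ acts on it. Sheafifying, we obtain an exact sequence
$$
0\to N_s\o\cO(-e-s)\to\dots\to N_0\o\cO(-e)\to\cN\to0
$$
with $R$-modules $N_c$ and differential $\partial(u)=\sum_lu_l\partial_l$, where the maps $\partial_l\colon N_c\to N_{c-1}$ are $R$-linear. Since $\cN$ is locally free, $(N_\bullet,\partial(u))$ is a resolution of $\cN(u)$ for every $u\ne0$.

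\emph{The module $M$.} Give $R$ the Hopf algebra structure in which the elements of $V$ are primitive. It is used only to form tensor products. Let
$$
T:=R\langle\xi_1,\dots,\xi_r,\eta_1,\dots,\eta_r\rangle,\qquad d\xi_l=x_l,\quad d\eta_l=x_l^{p-1}\xi_l,
$$
be Tate's free resolution of $\kk$ \cite{Tate}. Here the $\xi_l$ are exterior variables of degree $1$ and the $\eta_l$ are divided power variables of degree $2$. As a complex, $T$ is the tensor product of the periodic resolutions over the algebras $\kk[x_l]/(x_l^p)$. Let $\chi_l$ be the periodicity operator of the $l$-th factor, so $\chi_l$ replaces $\eta_l^{(n)}$ by $\eta_l^{(n-1)}$, with $\eta_l^{(-1)}=0$. The $\chi_l$ are commuting chain maps of degree $-2$.

Define a complex $C:=\bigoplus_cT\o N_c$, with $T_n\o N_c$ in homological degree $n-c$, and with differential
$$
(-1)^c\,d\o1+\sum_l\chi_l\o\partial_l\qquad\text{on }T\o N_c .
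$$
This squares to zero, since the $\chi_l$ commute and $\partial(u)^2=0$ identically in $u$. The complex $C$ has a finite filtration by shifted resolutions of the $N_c$, so its total homology is finite-dimensional. For a finite-dimensional self-injective algebra, the stable module category is equivalent to the bounded derived category modulo perfect complexes \cite[Theorem~2.1]{Ric}. Let $M$ be an $R$-module isomorphic to $C$ in this quotient.

\emph{A comparison map.} Fix $\alpha\ne0$, and put $\theta:=\theta_\alpha$ and $A:=\kk[\theta]$, a Hopf subalgebra of $R$. Let $T':=A\langle\xi,\eta\rangle$, with $d\xi=\theta$ and $d\eta=\theta^{p-1}\xi$, be the periodic resolution of $\kk$ over $A$, and let $\chi$ be its periodicity operator. We claim that there is an $A$-linear quasi-isomorphism $\phi\colon T'\to T$ with
\begin{equation}\label{eq:intertwine}
\chi_l\,\phi=\alpha_l^p\,\phi\,\chi\qquad\text{for all }l.
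\end{equation}

Put $\bar\xi:=\sum_l\alpha_l\xi_l$. In the Koszul complex $S\langle\xi_1,\dots,\xi_r\rangle$, the element
$$
\theta^{p-1}\bar\xi-\sum_l\alpha_l^px_l^{p-1}\xi_l
$$
is a cycle, since $\theta^p=\sum_l\alpha_l^px_l^p$ in $S$. So it equals $d\omega$ for some $\omega=\sum_{l<l'}f_{ll'}\xi_l\xi_{l'}$. We now regard $\omega$ as an element of $T$. Let $\omega^{(n)}$ be the sum of the products of $n$ distinct terms of $\omega$, one for each $n$-element set of terms. Each term $z$ satisfies $z\,dz=0$, so $d\omega^{(n)}=d\omega\cdot\omega^{(n-1)}$. Set
$$
\bar\eta^{(n)}:=\sum_{n_0+\dots+n_r=n}\omega^{(n_0)}\prod_{l=1}^r\alpha_l^{pn_l}\eta_l^{(n_l)} .
$$
Then
$$
d\bar\eta^{(n)}=\theta^{p-1}\bar\xi\,\bar\eta^{(n-1)},\qquad
d(\bar\xi\,\bar\eta^{(n)})=\theta\,\bar\eta^{(n)},\qquad
\chi_l\,\bar\eta^{(n)}=\alpha_l^p\,\bar\eta^{(n-1)} .
$$
Hence $\eta^{(n)}\mapsto\bar\eta^{(n)}$ and $\xi\eta^{(n)}\mapsto\bar\xi\bar\eta^{(n)}$ define a chain map $\phi$ satisfying \eqref{eq:intertwine}. It lifts the identity of $\kk$, which proves the claim.

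\emph{The restriction of $M$.} Let $C':=\bigoplus_cT'\o N_c$, graded like $C$, with differential $(-1)^cd\o1+\chi\o\partial(\alpha^p)$. By \eqref{eq:intertwine}, $\phi\o1\colon C'\to C$ is an $A$-linear chain map. Filtering by $c$ shows that it is a quasi-isomorphism.

Let $C''$ be the usual tensor product of the complexes $T'$ and $(N_\bullet,\partial(\alpha^p))$. Thus $T'_n\o N_c$ has degree $n+c$, and the differential is $(-1)^cd\o1+1\o\partial(\alpha^p)$. This complex is quasi-isomorphic to $\cN(\alpha^p)$. The maps $\chi^c\o1$ on $T'\o N_c$ define a surjective chain map $C'\to C''$. Its kernel $\bigoplus_cT'_{<2c}\o N_c$ is a bounded complex of finitely generated free $A$-modules.

Restriction from $R$ to $A$ preserves perfect complexes. So modulo perfect complexes of $A$-modules,
$$
M\cong C\cong C'\cong C''\cong\cN(\alpha^p).
$$
This says that $M$ and $\cN(\alpha^p)$ are isomorphic in the stable category of $A$.
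\end{proof}

\subsection{Two adjacent block sizes}
We now construct the bundles to which Proposition~\ref{prop:transfer} will be applied.

\begin{proposition}\label{prop:adjacent}
Let $1\le j\le p-2$. There are modules of constant Jordan type whose stable type has blocks of both sizes $j$ and $j+1$ and of no other size. The ratio $a_{j+1}/a_j$ can be made arbitrarily large, and also arbitrarily small.
\end{proposition}

\begin{proof}
Choose a positive multiple $Q$ of $p$, a number $h\in\{0,Q-p\}$, and a power $q$ of $p$ with $q\ge(j+1)Q$. For $g\in\{0,h\}$ and integers $a\ge0$, put
$$
\varphi_g(a):=a+\lfloor(a+g)/Q\rfloor .
$$
These functions are strictly increasing, and $\varphi_0\le\varphi_h\le\varphi_0+1$. For $[u]\in\PP'$ and $D\ge0$, define a homogeneous ideal of $S$ by
$$
I_g(D):=\sum_{\substack{m,n\ge0\\ n+\varphi_g(pm)\ge D}}\mm^n\,\Theta_u^m .
$$
Write $u=\alpha^p$ and $\theta=\theta_\alpha$, and extend $\theta$ to a basis $\theta,y_1,\dots,y_{r-1}$ of $V$. Then $\Theta_u=\theta^p$, so $I_g(D)$ is a monomial ideal in this basis. Since $p$ divides $Q$ and $g$, the number $\lfloor(a+g)/Q\rfloor$ is a non-decreasing function of $\lfloor a/p\rfloor$. It follows that
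\begin{equation}\label{eq:monomials}
\theta^ay^\beta\in I_g(D)\quad\Longleftrightarrow\quad\varphi_g(a)+|\beta|\ge D .
\end{equation}

Now take $D:=rq$, and let $\mm^{[q]}:=(x_1^q,\dots,x_r^q)=(\theta^q,y_1^q,\dots,y_{r-1}^q)$. Set
$$
\cN(u):=I_0(D)\Big/\Bigl(I_h(D+j+1)+\mm^{[q]}I_0(D-q)\Bigr).
$$
By \eqref{eq:monomials}, the denominator is contained in the numerator. It also contains $I_0(D+j+1)\supset\mm^{j+1}I_0(D)$. As $j+1<p$, the space $\cN(u)$ is an $R$-module.

\emph{A basis.} We have $\varphi_0(a+q)\ge\varphi_0(a)+q+\lfloor q/Q\rfloor$. By the choice of $q$, this gives
$$
\theta^qI_0(D-q)\subset I_0(D+j+1)\subset I_h(D+j+1).
$$
Moreover, $y_l^qI_0(D-q)$ is spanned by the monomials in $I_0(D)$ with $\beta_l\ge q$. So $\cN(u)$ has a basis consisting of the monomials $\theta^ay^\beta$ with $\beta\in\{0,\dots,q-1\}^{r-1}$ and
\begin{equation}\label{eq:interval}
\varphi_0(a)\ge n,\qquad\varphi_h(a)\le n+j,\qquad\text{where }n:=D-|\beta|\ge1 .
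\end{equation}

In each degree, the numerator and the denominator of $\cN(u)$ are fibrewise images of morphisms of vector bundles on $\PP'$. By the monomial description, their dimensions do not depend on $u$. Hence the $\cN(u)$ are the fibres of a vector bundle $\cN$ of finite rank, with an $\cO$-linear action of $R$.

\emph{The Jordan type.} For fixed $\beta$, the solutions $a$ of \eqref{eq:interval} form an interval, and the corresponding monomials span one Jordan block for $\theta$. Let $a_0\ge1$ be minimal with $\varphi_0(a_0)\ge n$. Since $j+h\le Q$,
$$
\varphi_h(a_0+j-1)\le\varphi_0(a_0-1)+j+1\le n+j ,
$$
whereas $\varphi_h(a_0+j+1)\ge n+j+1$. So the block has size $j$ or $j+1$. It has size $j+1$ exactly when $\varphi_h(a_0+j)\le n+j$.

Write $n=(Q+1)e+f$ with $0\le f\le Q$. If $f=Q$, then $\varphi_0(a_0)=n+1$, and the block has size $j$. If $f<Q$, then $a_0=Qe+f$ and
$$
\varphi_h(a_0+j)=n+j+\lfloor(f+j+h)/Q\rfloor .
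$$
In both cases, the block has size $j+1$ if and only if $f<Q-j-h$. In particular, the Jordan type of $\theta_\alpha$ on $\cN(\alpha^p)$ does not depend on $\alpha$. Proposition~\ref{prop:transfer} gives a module $M$ on which every $\theta_\alpha$ has this stable type. The number of blocks $[p]$ is then determined by $\dim M$, so $M$ has constant Jordan type.

\emph{The ratio.} Fix $\beta_2,\dots,\beta_{r-1}$ and let $\beta_1$ vary. Each residue $f$ occurs either $\lfloor q/(Q+1)\rfloor\ge1$ times or once more. As $0<Q-j-h\le Q$, both block sizes occur, and
$$
\frac{a_{j+1}}{a_j}\longrightarrow\frac{Q-j-h}{j+h+1}\qquad\text{as }q\to\infty .
$$
As $Q\to\infty$, this limit tends to infinity for $h=0$, and to zero for $h=Q-p$.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:classification}
For $X=\bigoplus_{i=1}^{p-1}L_{i-1}^{\oplus a_i}$ and any $r\ge2$, the following are equivalent.

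(a) $X^{\oplus n}$ is realizable for some $n\ge1$.

(b) Every interior run of $X$ has at least two elements.

(c) Every non-invertible simple summand of $X$ is a summand of $L_1\o X$.
\end{theorem}

\begin{proof}
Conditions (b) and (c) are equivalent by \eqref{eq:fusion}, and (a) implies (b) by Corollary~\ref{cor:runs}.

Assume (b). Let $\Gamma\subset\mathbb Q^{p-1}$ consist of the non-negative rational combinations of the multiplicity vectors of realizable objects. Realizable objects are closed under direct sums, so it suffices to show $(a_i)_i\in\Gamma$. We may treat each run separately. A run with one element is $\{1\}$ or $\{p-1\}$, and is realized by copies of $\kk$ or $\Omega\kk$.

For a longer run, split each multiplicity other than the first and the last into two halves. This writes the vector as a sum of vectors with positive entries in two adjacent places $j,j+1$ and zeros elsewhere. By Proposition~\ref{prop:adjacent}, each of them lies in the cone spanned by two realizable vectors with the same support, one of larger and one of smaller ratio. So it lies in $\Gamma$.
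\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Few blocks}
In rank two, multiples are needed only when there is an interior run.

\begin{proposition}\label{prop:few}
Assume $r=2$. Every $X\in\Ver_p$ without interior runs is realizable. An object of length less than $p$ is realizable if and only if it has no interior run.
\end{proposition}

\begin{proof}
Let $a_1,\dots,a_d$ be positive integers with $d\le p-1$, and set $n_e:=a_d+a_{d-1}+\dots+a_{d-e}$ for $0\le e<d$. Let $M_e$ be the space of polynomials in one variable $z$ of degree less than $n_e$. As $n_e<n_{e+1}$, we can make $M:=\bigoplus_eM_e$ into an $R$-module by letting $x_1$ act by the inclusions $M_e\to M_{e+1}$ and $x_2$ by multiplication with $z$, with both acting as zero on $M_{d-1}$.

Every non-zero $\theta$ maps $M_e$ injectively to $M_{e+1}$ for $e<d-1$. So all Jordan blocks end in $M_{d-1}$, and $a_{d-e}$ of them start in $M_e$. This realizes an arbitrary run containing $1$. Applying $\Omega$ realizes an arbitrary run containing $p-1$. The first claim follows by taking direct sums. The second then follows from Corollary~\ref{cor:runs}.
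\end{proof}

For example, let $p\ge5$. The stable constant Jordan types with two blocks in rank two are exactly
$$
[1][1],\qquad[1][p-1],\qquad[p-1][p-1],\qquad[1][2],\qquad[p-2][p-1].
$$
By Theorem~\ref{thm:bounds}(b), only the first three occur for $r\ge3$. This settles the case studied in \cite{Bal}.

\subsection{Symmetric and exterior degrees}\label{sec:degrees}
Assume $p>2$. As in \cite{CFNO}, let $m(X)$ and $n(X)$ be the largest degrees in which the symmetric and the exterior powers of $X\in\Ver_p$ are non-zero. By \cite[Sections~2.2 and~3.2]{CFNO}, both are additive under direct sums, and
$$
n(L_{i-1})=i,\qquad m(L_{i-1})=p-i\qquad\text{for }2\le i\le p-2 ,
$$
while $m(\one)=n(L_{p-2})=\infty$. In these terms, Benson's theorem \cite{Ben10} says that $m(X)+n(X)\ne p$ for realizable $X$. It is the first case of a divisibility statement.

\begin{corollary}
If $X$ is realizable and $m(X)+n(X)$ is finite, then $p^2$ divides $m(X)+n(X)$.
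\end{corollary}

\begin{proof}
The object $X$ has no invertible summand, so $m(X)+n(X)=p\len(X)$ and all runs of $X$ are interior. By Corollary~\ref{cor:runs}, $p$ divides $\len(X)$.
\end{proof}

The value $p^2$ occurs for $r=2$ and $p\ge5$. Indeed, the module $\mm^{p-2}R/\mm^{p+1}R$ has constant Jordan type, since it is preserved by linear changes of variables. Its monomial basis shows that it has two blocks $[2]$ and $p-2$ blocks $[3]$.

\subsection{Finite group schemes}
In \cite{CFP}, constant Jordan type is defined for any finite group scheme $G$ by restricting along all $\pi$-points. Suppose that $G$ has a subgroup scheme isomorphic to
$$
(\mathbb Z/p)^2,\qquad\mathbb Z/p\times\mathbb G_{a(1)},\qquad\mathbb G_{a(1)}^2\qquad\text{or}\qquad\mathbb G_{a(2)} .
$$
The group algebra of this subgroup is $\kk[x_1,x_2]/(x_1^p,x_2^p)$, and every non-zero $\theta\in V$ defines a $\pi$-point of $G$. Hence Theorem~\ref{thm:B} holds for all $G$-modules of constant Jordan type. This covers every finite group of $p$-rank at least two.

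Some hypothesis on $G$ is needed. For $p\ge5$, the simple restricted $\mathfrak{sl}_2$-module of dimension $i$ has constant Jordan type $[i]$.

\end{document}
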